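\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dss}{\,\frac{ds}{s}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Sharp dimension-free stability of the\\ functional Blaschke--Santal\'o inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We strengthen the functional Blaschke--Santal\'o inequality of Fradelizi and Meyer by a remainder term: a universal constant times the squared $L^1$ distance to the ellipsoidal pairs. The exponent is optimal. The constant depends neither on the dimension nor on the profile $\rho$, and no symmetry, log-concavity or monotonicity is assumed. For arbitrary convex bodies we deduce sharp dimension-free stability in the symmetric difference metric. We also determine the optimal order of stability in the Banach--Mazur distance in every dimension.
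\end{abstract}

\section{Introduction}

Throughout, $c,C$ are positive universal constants, and $c_n,C_n$ depend only on $n$. Their values may change from line to line. The unit ball $B_2^n$ has volume $\omega_n$, and $\sigma$ is the uniform probability measure on $S^{n-1}$.

Let $\cF$ be the set of measurable $f:\R^n\to[0,\infty)$ with $0<\int f<\infty$, and put $\bar f=f/\int f$. A \emph{profile} is a measurable $\rho:[0,\infty)\to[0,\infty)$ such that $Z_\rho=\int_{\R^n}\rho(|x|^2)\,dx$ is positive and finite. The main theorem of Fradelizi and Meyer \cite{FM} says that for each log-concave $f\in\cF$ there is $z\in\R^n$ such that the condition
\begin{equation}\label{dual}
f(z+x)\,g(z+y)\le\rho(\ip xy)^2\qquad\text{whenever }\ip xy>0
\end{equation}
implies $\int f\int g\le Z_\rho^2$. This extends results of Ball \cite{Ball} and of Artstein-Avidan, Klartag and Milman \cite{AKM}. To describe the point $z$, set
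\[
p_{f,z}(\theta)=n\int_0^\infty f(z+r\theta)\,r^{n-1}dr .
\]
We call $z$ a \emph{centre} of $f$ if $p_{f,z}^{1+1/n}$ is $\sigma$-integrable and $\int\theta\,p_{f,z}(\theta)^{1+1/n}d\sigma(\theta)=0$. This means that the star body with radial function $p_{f,z}^{1/n}$ has its centroid at the origin. The point constructed in \cite{FM} is a centre.

\subsection*{Best previous results}

Lehec \cite{Leh} proved the same inequality for every $f\in\cF$, with a different choice of $z$. The following is known when the inequality is within a factor $1-\eps$ of equality.

\begin{itemize}
\item \emph{Functions.} Barthe, B\"or\"oczky and Fradelizi \cite{BBF} bounded the $L^1$ distance to the extremizers by $C_n\eps^{1/(32n^2)}$. They assume that $f,g,\rho$ are log-concave, $\rho$ is non-increasing and $z$ is a centre. They conjectured that the exponent can be replaced by an absolute constant.
\item \emph{Origin-symmetric convex bodies.} B\"or\"oczky, Patsalos and Saroglou \cite{BPS} recently obtained the optimal order $C_n\sqrt\eps$ in the symmetric difference metric. They deduced the bound $C_n\eps^{1/(n+1)}$ in the Banach--Mazur distance.
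\item \emph{General convex bodies.} Ball and B\"or\"oczky \cite{BB}, improving on \cite{Bor}, obtained the Banach--Mazur exponent $1/(3(n+1))$, up to a logarithmic factor. Cutting caps off a ball shows that it cannot exceed $2/(n+1)$ \cite{Bor}. In the plane, Ivaki \cite{Iv} obtained the exponent $1/4$, and $1/2$ for symmetric bodies.
\end{itemize}

For recent extensions in other directions, to several functions and to log-concave weights, see \cite{CLXX,W}.

\subsection*{New results}

For a positive definite matrix $T$, let $\rho_T(x)=Z_\rho^{-1}\det T\,\rho(|Tx|^2)$. This is a probability density. Define
\[
\cA=\cA(f,g,\rho,z)=\inf_T\Big(\|\bar f(z+\cdot)-\rho_T\|_1+\|\bar g(z+\cdot)-\rho_{T^{-1}}\|_1\Big)\in[0,4].
\]

\begin{theorem}\label{main}
There is a universal constant $c>0$ with the following property. Let $n\ge2$ and $f\in\cF$. There is $z\in\R^n$ such that, for every profile $\rho$ and every $g\in\cF$ satisfying \eqref{dual},
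\begin{equation}\label{maineq}
\int_{\R^n}f\int_{\R^n}g\ \le\ \big(1-c\,\cA^2\big)\Big(\int_{\R^n}\rho(|x|^2)\,dx\Big)^2 .
\end{equation}
Any centre of $f$ can be taken as $z$, in particular the Fradelizi--Meyer point when $f$ is log-concave. If $f$ is even, one can take $z=0$. The exponent $2$ cannot be lowered in any dimension.
\end{theorem}

Thus $C_n\eps^{1/(32n^2)}$ becomes $C\sqrt\eps$, and the concavity and monotonicity assumptions disappear. This proves the conjecture of \cite{BBF} with the best possible exponent. We need $n\ge 2$ because on the line \eqref{dual} allows the two half-lines to be rescaled independently.

For a convex body $K$, let $d_{BM}(K)$ be the infimum of $\log\lambda$ over all inclusions $a+E\subset K\subset a+\lambda E$, where $a\in\R^n$ and $E$ is an origin-centred ellipsoid.

\begin{theorem}\label{bodies}
Let $n\ge2$, and let $K\subset\R^n$ be a convex body whose centroid or Santal\'o point is the origin. Suppose that $|K||K^\circ|\ge(1-\eps)\omega_n^2$, where $0<\eps\le1/2$.

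{\rm(a)} There is an origin-centred ellipsoid $E$ with $|E|=|K|$ and $|K\triangle E|\le C\sqrt\eps\,|K|$.

{\rm(b)} We have
\[
d_{BM}(K)\le C_n\begin{cases}\sqrt\eps,&n=2,\\ \sqrt{\eps\log(1/\eps)},&n=3,\\ \eps^{2/(n+1)},&n\ge4.\end{cases}
\]
All these orders in $\eps$ are optimal, even among symmetric bodies.
\end{theorem}

Part (a) removes both the symmetry assumption and the dependence on the dimension from the stability theorem for the volume product in \cite{BPS}.

Both theorems rest on a stability estimate for Fathi's symmetrized Talagrand inequality \cite{Fa}. Let $\gamma_\Sigma$ be the centred Gaussian density with covariance $\Sigma$, and let $\gamma=\gamma_I$. Write $h$ for differential entropy and $D(\cdot\|\cdot)$ for relative entropy. For centred random vectors $X,Y$ with log-concave densities, put
\[
\cD(X,Y)=\sup\E\ip XY+n\log2\pi-h(X)-h(Y)
=D(X\|\gamma)+D(Y\|\gamma)-\tfrac12W_2^2(X,Y),
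\]
where the supremum is over couplings. This quantity is symmetric in $X,Y$ and invariant under $(X,Y)\mapsto(TX,T^{-\top}Y)$. We call $X$ \emph{isotropic} if it is centred and $\Cov X=I$.

\begin{theorem}\label{ent}
If $X,Y$ are log-concave, $X$ is isotropic and $Y$ is centred, then
\[
\cD(X,Y)\ge c\min\{1,\ D(X\|\gamma)+D(Y\|\gamma)\}.
\]
\end{theorem}

\subsection*{Method and credits}

We use the time-reversal coupling of Courtade, Fathi and Mikulincer \cite{CFM} (see also \cite{Leh2}), written in terms of Eldan's stochastic localization \cite{El}. The new observation is that the Wiener chaos expansion of this coupling leaves a remainder which controls the fluctuations of the covariance process (Lemma~\ref{key}). Deriving stability from such fluctuations is in the spirit of Eldan and Mikulincer \cite{EM}.

To pass to a general profile we use Ball's star bodies and the Pr\'ekopa--Leindler inequality on rays, as in \cite{FM,BBF}. This produces a separate dilation factor on each ray. The second new ingredient is a quantile and transport argument showing that these factors almost agree, with no loss in the exponent or in the dimension.

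\section{Quoted tools}

For matrices and tensors, $|\cdot|$ is the Hilbert--Schmidt norm. The Hellinger distance between probability densities is $d_H(u,v)=\|\sqrt u-\sqrt v\|_2$. It does not increase under push-forward, and it satisfies $\|u-v\|_1\le2d_H(u,v)$ and $d_H(u,v)^2\le D(u\|v)$. Besides classical facts, we use the following four results.

\medskip\noindent\textbf{(T1) Stochastic localization} (see \cite{El,KL}). Let $X$ be centred, with a compactly supported log-concave density. Let $\xi_s=sX+W_s$, where $W$ is an independent standard Brownian motion. Put $a_s=\E(X|\xi_s)$ and $A_s=\Cov(X|\xi_s)$. Conditioning on the whole path up to time $s$ gives the same quantities. There is a standard Brownian motion $B$, generating the same filtration as $\xi$, such that
\[
a_r=\int_0^rA_s\,dB_s,\qquad X=\int_0^\infty A_s\,dB_s,\qquad \frac d{ds}\E A_s=-\E A_s^2,\qquad 0\le A_s\le I/s .
\]
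As functions of $\xi_s$, we have $\nabla a_s=A_s$. The density $e^{-U_s}$ of $\xi_s$ satisfies $\nabla^2U_s=I/s-A_s$. De Bruijn's identity, in the form given in \cite{GSV}, reads
\begin{equation}\label{entropy}
h(X)=\frac n2\log(2\pi e)+\frac12\int_0^\infty\Big(\E\tr A_s-\frac n{1+s}\Big)ds .
\end{equation}

\noindent\textbf{(T2) E.~Milman's theorem} \cite{Mil}. The Poincar\'e constant of a log-concave probability measure $\pi$ is finite and at most $C\sup\Var_\pi\varphi$, the supremum being over $1$-Lipschitz functions $\varphi$.

\medskip\noindent\textbf{(T3) Talagrand's inequality on the sphere.} For $n\ge2$ and any probability measure $\nu$ on $S^{n-1}$, we have $W_2^2(\nu,\sigma)\le\frac2{n-1}D(\nu\|\sigma)$. This follows from the logarithmic Sobolev inequality on the sphere \cite{MW} and the Otto--Villani theorem \cite{OV}.

\medskip\noindent\textbf{(T4) Stability of the Pr\'ekopa--Leindler inequality on the line} (Figalli, van Hintum and Tiba \cite[Corollary 1.7]{FHT}). Let $F,G,H$ be probability densities on $\R$, let $\eta\in[0,1]$, and suppose that $H(\frac{s+t}2)\ge(1-\eta)\sqrt{F(s)G(t)}$ for all $s,t$. Then there are $b\in\R$ and a log-concave probability density $\ell$ such that $F(\cdot+b)$ and $G(\cdot-b)$ are both within $C\sqrt\eta$ of $\ell$ in $L^1$.

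Since $H\ge(1-\eta)\min\{F(\cdot+b),G(\cdot-b)\}$ and $\int H=1$, it follows that
\begin{equation}\label{PLstab}
\|H-\ell\|_1+\|F-H(\cdot-b)\|_1+\|G-H(\cdot+b)\|_1\le C\sqrt\eta .
\end{equation}

\section{Proof of Theorem \ref{ent}}

We may assume that $X$ and $Y$ are compactly supported. Indeed, condition them on large balls, recentre them and make $X$ isotropic again. The entropies, second moments and Wasserstein distances converge.

With the notation of (T1), set
\[
P_s=s\,\E A_s,\qquad m(s)=\E|sA_s-P_s|^2 .
\]
Let $Q_s$ and $\tilde m(s)$ be the same quantities for $Y$. Then $0\le P_s\le I$ and
\begin{equation}\label{ode}
s\,(\tr P_s)'=\tr(P_s-P_s^2)-m(s).
\end{equation}
We have $\tr P_s\le s\E|X|^2$. Also $\int_1^\infty\tr(I-P_s)\,ds/s<\infty$ by \eqref{entropy}, since $h(X)$ is finite. So $\tr(P_s-P_s^2)$ is integrable with respect to $ds/s$. By \eqref{ode}, $m$ is then integrable too, and $\tr P_s$ has a limit at infinity, which must be $n$. Hence
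\begin{equation}\label{total}
n=\int_0^\infty\big(\tr(P_s-P_s^2)-m(s)\big)\dss ,
\end{equation}
and similarly for $Y$.

\begin{lemma}\label{key}
$\displaystyle \cD(X,Y)\ge\frac12\int_0^\infty|P_s+Q_{1/s}-I|^2\dss+\frac18\int_0^\infty m(s)\dss$.
\end{lemma}

\begin{proof}
\emph{The coupling.} The process $\hat B_t=\int_{1/t}^\infty s^{-1}dB_s$ is a standard Brownian motion. Using (T1), realize $X$ as a functional of $B$, and $Y$ as a functional of $\hat B$. Expand both in iterated It\^o integrals with respect to $B$. The first-order terms are $\int s^{-1}P_s\,dB_s$ and $\int t^{-1}Q_t\,d\hat B_t=\int Q_{1/s}\,dB_s$.

Let $u$ and $v$ be the tensor-valued kernels of the higher-order terms of $X$ and $Y$. They are defined on the disjoint union
\[
\cS=\bigsqcup_{k\ge2}\{0<s_1<\dots<s_k\},
\]
equipped with Lebesgue measure. Write $s_-=s_1$ and $s_+=s_k$. By the It\^o isometry,
\begin{equation}\label{corr}
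\E\ip XY=\int_0^\infty\tr(P_sQ_{1/s})\dss+\int_\cS\ip uv .
\end{equation}
The higher-order part of $X$ is $\int(A_s-\E A_s)\,dB_s$. Conditioning it on the path of $B$ up to time $r$ gives $\int_{\{s_+\le r\}}|u|^2=\int_0^rm(s)s^{-2}ds$. The same holds for the kernel of $Y$ with respect to $\hat B$. Passing from $\hat B$ to $B$ acts on kernels by the unitary change of variables $t_i=1/s_i$, under which the largest time becomes $1/s_-$. Therefore
\begin{equation}\label{weights}
\int_\cS s_+|u|^2=\int_0^\infty m(s)\dss,\qquad \int_\cS\frac{|v|^2}{s_-}=\int_0^\infty\tilde m(s)\dss .
\end{equation}

\emph{The remainder.} Apply \eqref{entropy} to $X$ and $Y$, substituting $1/s$ for $s$ in the case of $Y$:
\[
n\log2\pi-h(X)-h(Y)=-n-\frac12\int_0^\infty\tr(P_s+Q_{1/s}-I)\dss .
\]
Replace the term $n$ on the right by the average of the two identities \eqref{total}, add \eqref{corr}, and use \eqref{weights}. This gives
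\begin{align}
2\cD(X,Y)&\ge\int_0^\infty|P_s+Q_{1/s}-I|^2\dss+\int_\cS\Big(s_+|u|^2+\frac{|v|^2}{s_-}+2\ip uv\Big)\notag\\
&\ge\int_0^\infty|P_s+Q_{1/s}-I|^2\dss+\int_\cS(s_+-s_-)|u|^2 .\label{rem}
\end{align}
The last integral equals $\int_0^\infty N(r)\,dr$, where $N(r)=\int_{\{s_-\le r<s_+\}}|u|^2$.

\emph{A lower bound for $N(r)$.} The vector $Z=X-a_r$ is a function of the past $(B_s)_{s\le r}$ and of the independent future $(B_s-B_r)_{s\ge r}$. The kernel of $Z-\E(Z|\text{future})$ is $u\mathbf 1_{\{s_-\le r<s_+\}}$. Replace the past by an independent copy and keep the future. This turns $Z,A_r$ into $Z',A_r'$, and
\[
\E|Z-Z'|^2=2\,\E|Z-\E(Z|\text{future})|^2=2N(r).
\]
Let $\E_0$ be the conditional expectation given both pasts. Under $\E_0$, the vectors $Z,Z'$ are centred, with covariances $A_r,A_r'\le I/r$. Moreover
\[
A_r-A_r'=\E_0[(Z-Z')\otimes Z]+\E_0[Z'\otimes(Z-Z')].
\]
For any square-integrable vector $V$, the Cauchy--Schwarz inequality applied to each row gives $|\E_0[V\otimes Z]|^2\le\|A_r\|_{\rm op}\,\E_0|V|^2$, and likewise for $Z'$. So $|A_r-A_r'|^2\le\frac4r\E_0|Z-Z'|^2$. Taking expectations, we get $2m(r)/r^2\le8N(r)/r$, that is, $N(r)\ge m(r)/(4r)$. Insert this in \eqref{rem}.
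\end{proof}

The next lemma lets us avoid any appeal to the recent solution of the Kannan--Lov\'asz--Simonovits conjecture (see \cite{BKL}).

\begin{lemma}\label{poin}
There is a universal $c_0>0$ with the following property. Let $\pi=e^{-U}dx$ be a probability measure, with $U$ smooth and $0\le\nabla^2U\le I$. If $\kappa>0$ and $\nabla^2U\ge\kappa I$ outside a set of $\pi$-measure at most $c_0$, then the Poincar\'e constant $R$ of $\pi$ is at most $C/\kappa$.
\end{lemma}

\begin{proof}
By (T2) there is a $1$-Lipschitz $\varphi$ with $\Var_\pi\varphi\ge2aR$, where $a>0$ is universal. Let $L=\Delta-\nabla U\cdot\nabla$, $t=aR/2$ and $\psi=e^{tL}\varphi$. We use standard properties of this semigroup \cite{BGL}. Since $U$ is convex, $e^{sL}\varphi$ is $1$-Lipschitz for all $s\ge0$. Hence $\Var_\pi\psi\ge\Var_\pi\varphi-2t\ge aR$, and so $\int|\nabla\psi|^2d\pi\ge a$. The spectral theorem and the integrated Bochner formula give
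\[
\frac1{aR}=\frac1{2t}\ge\int(L\psi)^2d\pi\ge\int\ip{\nabla^2U\,\nabla\psi}{\nabla\psi}\,d\pi\ge\kappa(a-c_0).
\]
Take $c_0=a/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ent}]
Write $\cD=\cD(X,Y)$. It is nonnegative by Lemma~\ref{key}, and we may assume that it is smaller than a suitable universal constant.

For a vector with covariance $\Sigma$, the best linear estimator based on $\xi_s$ has error covariance $P^\Sigma_s/s$, where $P_s^\Sigma=s\Sigma(I+s\Sigma)^{-1}$. Taking $\Sigma=\Cov Y$, we get $P_s\le P_s^I=\frac s{1+s}I$ and $Q_s\le P_s^\Sigma$. Put $d(s)=\tr(P_s^I-P_s)$. By \eqref{entropy},
\begin{equation}\label{KL}
2D(X\|\gamma)=\int_0^\infty d(s)\dss,\qquad 2D(Y\|\gamma_\Sigma)=\int_0^\infty\tr(P_s^\Sigma-Q_s)\dss .
\end{equation}

\emph{Step 1: one good time.} By Lemma~\ref{key} there is $r\in[3,6]$ with $m(r)\le16\cD$. Outside an event of probability at most $196\,m(r)$, we have $|rA_r-P_r|\le\frac1{14}$. Since $P_r\le\frac67I$, we then have $\nabla^2U_r=(I-rA_r)/r\ge I/84$. By Lemma~\ref{poin}, the law of $\xi_r$ has Poincar\'e constant at most $C$.

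The vector $\xi_r/(1+r)$ is the best linear estimator of $X$, and hence also of $a_r$. By orthogonality and the Poincar\'e inequality,
\[
\frac{d(r)}r=\E\Big|a_r-\frac{\xi_r}{1+r}\Big|^2\le\E|a_r-(\E A_r)\xi_r|^2\le C\,\E|A_r-\E A_r|^2 .
\]
Thus $d(r)\le C\cD$.

\emph{Step 2: all times.} Equation \eqref{ode} can be written as
\[
s\,d'(s)=\frac{1-s}{1+s}\,d(s)+|P_s^I-P_s|^2+m(s).
\]
It shows that $d(s)(1+s)^2/s$ is non-decreasing. So $\int_0^rd(s)\,ds/s\le(1+r)d(r)\le C\cD$.

For $s\ge r$ we have $\frac{1-s}{1+s}\le-\frac12$, and always $|P_s^I-P_s|^2\le d(s)^2$. So as long as $d\le1/4$ on $[r,t]$, we have $sd'\le-d/4+m$ there, and
\[
d(t)+\frac14\int_r^td(s)\dss\le d(r)+\int_r^tm(s)\dss\le C\cD .
\]
For small $\cD$ the right side is less than $1/4$. By continuity the estimate holds for all $t\ge r$. By \eqref{KL}, $D(X\|\gamma)\le C\cD$. By the symmetry and linear invariance of $\cD$, also $D(Y\|\gamma_\Sigma)\le C\cD$.

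\emph{Step 3: the covariance of $Y$.} A matrix $0\le R\le I$ satisfies $|R|^2\le\tr R$. So \eqref{KL}, Lemma~\ref{key} and the triangle inequality give $\int_1^2|P_s^I+P_{1/s}^\Sigma-I|^2ds\le C\cD$. If $\lambda_i$ are the eigenvalues of $\Sigma$, the matrix in this integral has eigenvalues $\frac{s(\lambda_i-1)}{(1+s)(s+\lambda_i)}$. Hence $\sum_i(\lambda_i-1)^2/(2+\lambda_i)^2\le C\cD$. For small $\cD$ this forces all $\lambda_i\in[\frac12,2]$ and $\sum_i(\lambda_i-1)^2\le C\cD$. Finally,
\[
D(Y\|\gamma)=D(Y\|\gamma_\Sigma)+\frac12\sum_i(\lambda_i-1-\log\lambda_i)\le C\cD .\qedhere
\]
\end{proof}

\section{The Gaussian profile}

\begin{proposition}\label{gauss}
Let $f,g\in\cF$ satisfy $f(x)g(y)\le e^{-\ip xy}$ for all $x,y$. Suppose that $\bar f$ has a finite first moment and barycentre $0$. Define $\delta$ by $\int f\int g=e^{-\delta}(2\pi)^n$. Then $\delta\ge0$, and for some positive definite $\Sigma$,
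\[
d_H(\bar f,\gamma_\Sigma)+d_H(\bar g,\gamma_{\Sigma^{-1}})\le C\sqrt\delta .
\]
\end{proposition}

\begin{proof}
Write $f^\circ(y)=\inf\{e^{-\ip xy}/f(x):f(x)>0\}$. This function is log-concave and $f^\circ\ge g$. Since $f$ is centred, $0$ is interior to the convex hull of finitely many points of $\{f>0\}$. So $f^\circ$ decays exponentially and belongs to $\cF$.

Let $v$ be the barycentre of $f^\circ$, and put $G=f^\circ(\cdot+v)$ and $F=G^\circ$. Then $F(x)\ge f(x)e^{\ip xv}$, and $F\in\cF$ because $G$ is centred. By Jensen's inequality,
\begin{equation}\label{chain}
\int f\le\int f(x)e^{\ip xv}dx\le\int F,\qquad\int g\le\int G .
\end{equation}
Let $X,Y$ have densities $\bar F,\bar G$, and let $b=\E X$. Since $\E Y=0$, every coupling satisfies
\[
\log\Big(\int F\int G\Big)=h(X)+h(Y)+\E\log\big(F(X)G(Y)\big)\le h(X)+h(Y)-\E\ip{X-b}Y .
\]
Therefore
\begin{equation}\label{chain2}
e^{-\delta}(2\pi)^n\le\int F\int G\le(2\pi)^ne^{-\cD(X-b,Y)}\le(2\pi)^n .
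\end{equation}
This proves $\delta\ge0$. It also gives $\cD(X-b,Y)\le\delta$, $\int F\le e^\delta\int f$ and $\int G\le e^\delta\int g$.

Since $d_H\le\sqrt2$, we may now assume that $\delta$ is small. After dual linear changes of the variables $x$ and $y$, the vector $X-b$ is isotropic. Theorem~\ref{ent} gives
\begin{equation}\label{close}
d_H(\bar F(\cdot+b),\gamma)+d_H(\bar G,\gamma)\le C\sqrt\delta .
\end{equation}

It remains to control $b$ and $v$. We use the following observation. Let $Z$ be centred, with density within $1/10$ of $\gamma$ in $L^1$, and suppose that $\E e^{\ip Zw}\le e^\delta$. The event $\ip Zw\ge|w|$ has probability at least $1/10$. So
\begin{equation}\label{tilt}
|w|^2/20\le\E\big(e^{\ip Zw}-1-\ip Zw\big)\le e^\delta-1 .
\end{equation}

The functions $F(\cdot+b)$ and $Ge^{\ip b\cdot}$ satisfy the hypotheses of the proposition. (The second is integrable, being at most $F(\cdot+b)^\circ$.) By the part already proved, the product of their integrals is at most $(2\pi)^n$. With \eqref{chain2} this gives $\E e^{\ip Yb}\le e^\delta$, so $|b|^2\le C\delta$ by \eqref{tilt}. As $d_H(\gamma,\gamma(\cdot-b))\le|b|$, we get $d_H(\bar F,\gamma)\le C\sqrt\delta$.

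By Jensen's inequality, $\int\sqrt{fF}\ge\int fe^{\ip xv/2}\ge\int f$. Hence $\int\sqrt{\bar f\bar F}\ge e^{-\delta/2}$, so $d_H(\bar f,\bar F)^2\le\delta$ and $d_H(\bar f,\gamma)\le C\sqrt\delta$. Now apply \eqref{tilt} with $Z$ of density $\bar f$ and $w=v$, which is allowed by \eqref{chain}. This gives $|v|^2\le C\delta$. Finally, $g\le G(\cdot-v)$ gives $d_H(\bar g,\bar G(\cdot-v))^2\le\delta$. By \eqref{close}, $d_H(\bar g,\gamma)\le C\sqrt\delta$.
\end{proof}

\section{Theorem \ref{main} at a centre}\label{centre}

Assume that \eqref{dual} holds with $z=0$, and define the \emph{deficit} $\delta$ by $\int f\int g=e^{-\delta}Z_\rho^2$. We show that if $0$ is a centre of $f$, then $\delta\ge0$ and $\cA\le C\sqrt\delta$. Since $\cA\le4$, this implies \eqref{maineq}.

Multiplying $f,g,\rho$ by constants, we arrange that
\begin{equation}\label{norm}
Z_\rho=\omega_n,\qquad\int f=\int g=e^{-\delta/2}\omega_n .
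\end{equation}
Put $p=p_{f,0}$ and $q=p_{g,0}$, so that $\int p\,d\sigma=\int q\,d\sigma=e^{-\delta/2}$. Decreasing $f$ and $g$ on null sets preserves \eqref{dual}. So we may assume that they are Borel and that $p,q$ are finite everywhere on the sphere. For $\theta,\phi\in S^{n-1}$ define functions on $\R$ by
\[
F_\theta(s)=ne^{ns}f(e^s\theta),\qquad G_\phi(s)=ne^{ns}g(e^s\phi),\qquad H(s)=ne^{ns}\rho(e^{2s}).
\]
Their integrals are $p(\theta)$, $q(\phi)$ and $1$. If $\kappa=\ip\theta\phi>0$, then \eqref{dual} becomes
\begin{equation}\label{rays}
\kappa^{n/2}\sqrt{F_\theta(s)G_\phi(t)}\le H\Big(\frac{s+t+\log\kappa}2\Big).
\end{equation}
The Pr\'ekopa--Leindler inequality gives
\begin{equation}\label{lambda}
\lambda(\theta,\phi):=\ip\theta\phi_+^{n/2}\sqrt{p(\theta)q(\phi)}\le1 .
\end{equation}

If $f$ is even, apply \eqref{lambda} to $\pm\theta$, with $\phi$ running through a basis contained in $\{q>0\}$. This shows that $p$ is bounded, so $0$ is a centre. Thus the even case is included in what follows. From now on, $0$ is a centre of $f$.

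\subsection{The angular marginals}

Let $\bar p=e^{\delta/2}p$ and $\bar q=e^{\delta/2}q$, and put
\[
\alpha=(1-\sqrt p)+\tfrac12(1-\sqrt p)^2,\qquad\beta=(1-\sqrt q)+\tfrac12(1-\sqrt q)^2,\qquad\eta=1-\sqrt{pq}.
\]
By \eqref{lambda} with $\phi=\theta$, we have $0\le\eta\le1$.

\begin{lemma}\label{ang}
We have $\delta\ge0$. After replacing $(f,g)$ by $(f\circ T,g\circ T^{-\top})$ for a suitable $T$ with $\det T=1$, we have, with respect to $\sigma$,
\begin{gather}
\|\bar p-1\|_1+\|\bar q-1\|_1+\|\sqrt p-1\|_2+\|\sqrt q-1\|_2\le C\sqrt\delta,\label{ang1}\\
\int\alpha\,d\sigma\le C\delta,\qquad\int\beta\,d\sigma\le C\delta,\qquad\int\eta\,d\sigma\le C\delta .\label{ang2}
\end{gather}
Moreover, for all $\theta,\phi\in S^{n-1}$,
\begin{equation}\label{ang3}
1-\lambda(\theta,\phi)\le\alpha(\theta)+\beta(\phi)+\frac n2|\theta-\phi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The formula for $p$ defines a $(-n)$-homogeneous function on $\R^n\setminus\{0\}$. Let $f^\sharp(x)=\exp(-\frac12p(x)^{-2/n})$, with value $0$ if $x=0$ or $p(x)=0$. Define $g^\sharp$ similarly. By \eqref{lambda} and the arithmetic--geometric mean inequality, $f^\sharp(x)g^\sharp(y)\le e^{-\ip xy}$ for all $x,y$. Polar coordinates show that $\int f^\sharp\int g^\sharp=e^{-\delta}(2\pi)^n$. They also show that $f^\sharp$ has barycentre $0$, because $0$ is a centre of $f$. So Proposition~\ref{gauss} applies.

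Since $(f\circ T)^\sharp=f^\sharp\circ T$, we can choose $T$ with $\det T=1$ so that $\Sigma$ is a multiple of $I$. The map $x\mapsto x/|x|$ then sends both Gaussians to $\sigma$. It sends the normalizations of $f^\sharp$ and $g^\sharp$ to $\bar p\,\sigma$ and $\bar q\,\sigma$. So $d_H(\bar p,1)+d_H(\bar q,1)\le C\sqrt\delta$, which gives \eqref{ang1}.

Next, $\int\alpha\,d\sigma=\|\sqrt p-1\|_2^2+\frac12(1-e^{-\delta/2})\le C\delta$, and likewise for $\beta$. The identity $1-xy=(1-x)+(1-y)-(1-x)(1-y)$ gives
\[
1-\sqrt{p(\theta)q(\phi)}\le\alpha(\theta)+\beta(\phi).
\]
Taking $\phi=\theta$ completes the proof of \eqref{ang2}. Finally let $k=\ip\theta\phi_+^{n/2}$. Since $\alpha,\beta\ge-\frac12$,
\[
1-\lambda(\theta,\phi)\le(1-k)+k\big(\alpha(\theta)+\beta(\phi)\big)\le\alpha(\theta)+\beta(\phi)+2(1-k).
\]
As $n\ge2$, Bernoulli's inequality gives $2(1-k)\le n(1-\ip\theta\phi)=\frac n2|\theta-\phi|^2$.
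\end{proof}

We work in the position given by the lemma. This does not change $\cA$: if $S$ is invertible and $T=(S^\top S)^{1/2}$, then $|Sx|=|Tx|$ and $|S^{-\top}y|=|T^{-1}y|$. We may also assume that $\delta$ is smaller than a suitable universal constant.

\subsection{Individual rays and a good quantile}

Suppose that $\eta(\theta)<1$. By \eqref{rays} with $\phi=\theta$ and by \eqref{PLstab}, there is $b(\theta)\in\R$ with
\begin{equation}\label{eachray}
\Big\|\frac{F_\theta}{p(\theta)}-H(\cdot-b(\theta))\Big\|_1+\Big\|\frac{G_\theta}{q(\theta)}-H(\cdot+b(\theta))\Big\|_1\le C\sqrt{\eta(\theta)} .
\end{equation}
We shall not need $b$ to be measurable. Some $\theta$ has $\eta(\theta)\le C\delta$. For this $\theta$, \eqref{PLstab} also gives a log-concave probability density $\ell$ with $\|H-\ell\|_1\le C\sqrt\delta<1/72$. Take $\ell$ upper semicontinuous and let $M=\max\ell$. The total variation of $\ell$ is $2M$, so
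\begin{equation}\label{shift}
\|H(\cdot-b)-H(\cdot-b')\|_1\le C\sqrt\delta+2\min\{M|b-b'|,1\}\qquad(b,b'\in\R).
\end{equation}

Let $\Phi(t)=\int_{-\infty}^tH$. We claim that there is $t_0$ such that $u=\Phi(t_0)$ satisfies
\begin{equation}\label{quant}
\min\{M|t-t_0|,1\}\le36\,|\Phi(t)-u|\qquad\text{for all }t\in\R .
\end{equation}
In particular $0<u<1$.

To prove this, let $J$ be the interval $\{\ell\ge M/e\}$. By log-concavity, $|\{\ell\ge Me^{-k}\}|\le\max\{1,k\}|J|$ for $k>0$. Integrating against $Me^{-k}dk$ gives $1\le2M|J|$. So each third of $J$ has length at least $1/(6M)$. By the weak $(1,1)$ inequality, the uncentred maximal function of $|H-\ell|$ exceeds $M/6$ on a set of measure at most $12\|H-\ell\|_1/M<1/(6M)$. Choose $t_0$ in the middle third of $J$, outside this set. For $|t-t_0|\le1/(6M)$ we get
\[
|\Phi(t)-u|\ge\Big(\frac1e-\frac16\Big)M|t-t_0|\ge\frac M6|t-t_0|.
\]
Since $\Phi$ is monotone, \eqref{quant} follows.

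\subsection{The shifts almost agree}

Let $s_\theta$ and $t_\phi$ be the smallest $u$-quantiles of the densities $F_\theta/p(\theta)$ and $G_\phi/q(\phi)$. If $p(\theta)=0$ set $s_\theta=t_0$, and if $q(\phi)=0$ set $t_\phi=t_0$. These are Borel functions on the sphere. Let $s_*$ be a median of $s_\theta$ under $\sigma$. Put $\chi(t)=\max\{-1,\min\{t,1\}\}$ and
\[
U(\theta)=\chi\big(M(s_*-s_\theta)\big),\qquad V(\phi)=\chi\big(M(s_*+t_\phi-2t_0)\big).
\]

\begin{lemma}\label{sync}
$\int U^2d\sigma\le C\delta$.
\end{lemma}

\begin{proof}
Suppose that $\lambda=\lambda(\theta,\phi)>0$. Let $\kappa=\ip\theta\phi$ and $w=\frac12(s_\theta+t_\phi+\log\kappa)$. Using \eqref{rays}, apply the Pr\'ekopa--Leindler inequality to the restrictions of $F_\theta$ and $G_\phi$ to $(-\infty,s_\theta]$ and $(-\infty,t_\phi]$. Then apply it to their restrictions to the complementary half-lines. We obtain
\[
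\lambda u\le\Phi(w),\qquad\lambda(1-u)\le1-\Phi(w).
\]
So $|\Phi(w)-u|\le1-\lambda$, and \eqref{quant} gives
\[
\min\{M|s_\theta+t_\phi-2t_0+\log\kappa|,\,2\}\le72(1-\lambda).
\]
The function $\chi$ is non-decreasing and $1$-Lipschitz, with values in $[-1,1]$. Hence $U(\theta)-V(\phi)\le\min\{M(2t_0-s_\theta-t_\phi)_+,2\}$, and $|U(\theta)-V(\theta)|\le\min\{M|s_\theta+t_\theta-2t_0|,2\}$. Since $\log\kappa\le0$, with equality when $\phi=\theta$, we conclude that
\begin{equation}\label{UV}
U(\theta)-V(\phi)\le72\big(1-\lambda(\theta,\phi)\big),\qquad|U(\theta)-V(\theta)|\le72\,\eta(\theta).
\end{equation}
These bounds are trivial when the corresponding $\lambda$ vanishes, so they hold everywhere.

Let $\bar U=\int U\,d\sigma$, $v=\Var_\sigma U$ and $\tau=1/288$. Consider the probability measure $\nu=(1+\tau(U-\bar U))\sigma$. From $\log x\le x-1$ we get $D(\nu\|\sigma)\le\tau^2v$. By (T3) there is a coupling of $\theta\sim\nu$ and $\phi\sim\sigma$ with $\frac n2\E|\theta-\phi|^2\le2\tau^2v$. Integrate the first inequality of \eqref{UV} against this coupling and use \eqref{ang3}:
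\[
\bar U+\tau v-\int V\,d\sigma\le72\Big(\int(\alpha+\beta)\,d\sigma+\tau\int\alpha\,(U-\bar U)\,d\sigma+2\tau^2v\Big).
\]
By \eqref{UV} and \eqref{ang2}, $|\bar U-\int V\,d\sigma|\le C\delta$. By \eqref{ang1},
\[
\int\alpha\,(U-\bar U)\,d\sigma\le\|\sqrt p-1\|_2\sqrt v+\|\sqrt p-1\|_2^2\le C\sqrt{\delta v}+C\delta .
\]
Since $144\tau^2=\tau/2$, it follows that $v\le C\delta+C\sqrt{\delta v}$. Hence $v\le C\delta$. Finally, $0$ is a median of $U$, so $|\bar U|\le\sqrt v$ and $\int U^2d\sigma\le2v$.
\end{proof}

\subsection{Conclusion}

Let $b_0=s_*-t_0$. If $\eta(\theta)<1$, then \eqref{eachray} gives $|\Phi(s_\theta-b(\theta))-u|\le C\sqrt{\eta(\theta)}$. By \eqref{quant} and the triangle inequality,
\[
\min\{M|b(\theta)-b_0|,1\}\le C\sqrt{\eta(\theta)}+|U(\theta)| .
\]
Combining this with \eqref{eachray} and \eqref{shift}, we get
\[
\|F_\theta-H(\cdot-b_0)\|_1+\|G_\theta-H(\cdot+b_0)\|_1\le|p(\theta)-1|+|q(\theta)-1|+C\big(\sqrt\delta+\sqrt{\eta(\theta)}+|U(\theta)|\big).
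\]
This bound is trivially true when $\eta(\theta)=1$. Integrate it over the sphere. By Lemmas~\ref{ang} and~\ref{sync}, the right side has integral at most $C\sqrt\delta$. In polar coordinates, the integral of the left side is
\[
\|f/\omega_n-\rho_T\|_1+\|g/\omega_n-\rho_{T^{-1}}\|_1,\qquad T=e^{-b_0}I .
\]
By \eqref{norm}, $\cA\le C\sqrt\delta$. This proves \eqref{maineq} at every centre. \qed

\section{Existence of the point $z$}

We now complete the proof of Theorem~\ref{main}, apart from sharpness. Let $f\in\cF$ and $f_k=\min\{f,k\}\mathbf 1_{kB_2^n}$, with $k$ large. Polar coordinates give
\begin{equation}\label{cont}
\|p_{f,z}-p_{f',z'}\|_{L^1(\sigma)}\le\omega_n^{-1}\|f(z+\cdot)-f'(z'+\cdot)\|_1 .
\end{equation}
The functions $p_{f_k,z}$ are uniformly bounded for $|z|\le2k$. So the vector field $z\mapsto\int\theta\,p_{f_k,z}^{1+1/n}d\sigma$ is continuous on this ball. On its boundary the field points strictly inward, since there $p_{f_k,z}(\theta)=0$ unless $\ip\theta z<0$. As in \cite{FM}, Brouwer's theorem gives a zero $z_k$, which is a centre of $f_k$.

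Fix a universal $\delta_1\in(0,1)$ so small that the right side of \eqref{ang1} is at most $1/10$ when $\delta\le\delta_1$. There are two cases.

\smallskip
\emph{Case 1: for infinitely many $k$, every pair $(g,\rho)$ satisfying \eqref{dual} for $f_k$ at $z_k$ has deficit at least $\delta_1$.} Choose such a $k$ with $\int f\le e^{\delta_1/2}\int f_k$, and let $z=z_k$. If \eqref{dual} holds for $f$, it holds for $f_k$. Hence $\int f\int g\le e^{-\delta_1/2}Z_\rho^2$. Since $\cA\le4$, this gives \eqref{maineq}.

\smallskip
\emph{Case 2: for all large $k$, some such pair has deficit less than $\delta_1$.} We show that $f$ has a centre, so that Section~\ref{centre} applies. Let $K_k$ be the star body with radial function $p_{f_k,z_k}^{1/n}$. Its volume is $\int f_k$. Apply Lemma~\ref{ang} to $f_k$ and this pair. It has two consequences, both invariant under linear maps.

First, $\|\bar p-1\|_1\le1/10$. So every half-space with $z_k$ on its boundary carries at least $2/5$ of the mass of $f_k$. Since $f_k\uparrow f\in L^1$, the sequence $(z_k)$ is bounded.

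Second, $\sigma\{\bar q\ge1/2\}\ge4/5$, so this set meets every cap of measure $1/4$. For every $\theta$ there is thus $\phi$ with $\bar q(\phi)\ge1/2$ and $\ip\theta\phi\ge c_n$. By \eqref{lambda}, $\bar p\le C_n$. Therefore $K_k$ lies in an origin-centred ellipsoid $E_k$ with $|E_k|\le C_n|K_k|\le C_n\int f$.

Pass to a subsequence with $z_k\to z$. By \eqref{cont}, $p_{f_k,z_k}\to p_{f,z}$ in $L^1(\sigma)$. So $K_k$ converges in measure to a set of volume $\int f>0$. For some fixed $R$, the volumes $|E_k\cap RB_2^n|$ are then bounded below. Hence the shortest axes of the $E_k$ are bounded below. Since their volumes are bounded above, so are their longest axes. The functions $p_{f_k,z_k}$ are therefore uniformly bounded, and the identity $\int\theta\,p_{f_k,z_k}^{1+1/n}d\sigma=0$ passes to the limit. Thus $z$ is a centre of $f$. The constants $c_n,C_n$ served only for this compactness argument and do not enter \eqref{maineq}. \qed

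\section{Proof of Theorem \ref{bodies}}

Dilate $K$ so that $|K|=|K^\circ|$. One of $K,K^\circ$ has its centroid at the origin. Apply Lemma~\ref{ang} to their indicator functions, in the appropriate order, with $\rho=\mathbf 1_{[0,1]}$. The deficit is at most $2\eps$. Put $K$ in the position given by the lemma, and let $r_K$ and $h_K$ be its radial and support functions. The two angular functions are $r_K^n$ and $h_K^{-n}$.

If $E$ is the centred ball with $|E|=|K|$, then
\[
\frac{|K\triangle E|}{|K|}=\Big\|\frac{r_K^n}{\int r_K^n\,d\sigma}-1\Big\|_1\le C\sqrt\eps .
\]
This proves (a).

For (b), John's theorem lets us assume that $\eps$ is small in terms of $n$. Then $|K\triangle B_2^n|$ is small, and convexity gives $\frac12B_2^n\subset K\subset2B_2^n$. So \eqref{ang1} and the bound on $\eta=1-(r_K/h_K)^{n/2}$ in \eqref{ang2} yield
\[
\int\Big((r_K-1)^2+(h_K-1)^2+\frac{h_K}{r_K}-1\Big)d\sigma\le C_n\eps .
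\]
Let $V(x)=\frac12\|x\|_K^2$, where $\|\cdot\|_K$ is the gauge of $K$. Its Legendre transform is $V^*=\frac12h_K^2$. Then
\begin{equation}\label{gap}
\int(V+V^*-1)\,d\sigma=\int\Big(\frac12\Big(h_K-\frac1{r_K}\Big)^2+\frac{h_K}{r_K}-1\Big)d\sigma\le C_n\eps .
\end{equation}

We regularize by means of the Moreau envelope. Consider the $2$-homogeneous function
\[
w(z)=\min_x\Big(V(x)+\frac12|z-x|^2\Big)-\frac14|z|^2 .
\]
Each $z$ has a unique decomposition $z=x+y$ with $y\in\partial V(x)$, and $\nabla w(z)=y-z/2=(y-x)/2$. By the monotonicity of $\partial V$, the map $\nabla w$ is $\frac12$-Lipschitz. The subgradient inequalities for $V$ at $x$ and for $V^*$ at $y$, together with $V(x)+V^*(y)=\ip xy$, give
\[
V(z/2)+V^*(z/2)\ge\tfrac12|z|^2-\ip xy=\tfrac14|z|^2+|\nabla w(z)|^2 .
\]
On the sphere, $|\nabla w|^2=4w^2+|\nabla_Sw|^2$, where $\nabla_S$ is the spherical gradient. By \eqref{gap} and homogeneity,
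\[
\|w\|_{H^1(S^{n-1})}^2\le C_n\eps .
\]
Since $\nabla w$ is $\frac12$-Lipschitz, the spherical Laplacian satisfies $\|\Delta_Sw\|_\infty\le C_n$. Hence $\|w-e^{t\Delta_S}w\|_\infty\le C_nt$.

The spherical harmonics of degree $k$ form an eigenspace of $-\Delta_S$, with eigenvalue $k(k+n-2)\ge k^2$ and dimension $N_k\le C_n(1+k)^{n-2}$. On this space, $\|\cdot\|_\infty\le\sqrt{N_k}\|\cdot\|_2$. The Cauchy--Schwarz inequality gives, for $0<t\le1/2$,
\[
\|w\|_{L^\infty(S^{n-1})}\le C_nt+C_n\sqrt\eps\,\Big(\sum_{k\ge0}(1+k)^{n-4}e^{-2tk^2}\Big)^{1/2}.
\]
The sum is at most $C$ if $n=2$, at most $C\log(1/t)$ if $n=3$, and at most $C_nt^{-(n-3)/2}$ if $n\ge4$. Take $t=\eps$ if $n\le3$, and $t=\eps^{2/(n+1)}$ if $n\ge4$. This bounds $\|w\|_{L^\infty(S^{n-1})}$ by the right side of (b).

Finally, let $\theta$ be a point where $r_K$ attains its maximum or its minimum, and let $r=r_K(\theta)$. Then $h_K(\theta)=r$, so $\theta/r^2\in\partial V(\theta)$. At $z=(1+r^{-2})\theta$, Euler's identity gives $w(z)=\frac12\ip{\nabla w(z)}z=\frac14(r^{-4}-1)$. Therefore
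\[
w(\theta)=\frac{1-r^2}{4(1+r^2)} .
\]
Since $r\in[\frac12,2]$, we get $d_{BM}(K)\le\log(\max r_K/\min r_K)\le C\|w\|_{L^\infty(S^{n-1})}$. This proves (b). \qed

\section{Sharpness}

Let $\psi\ge0$ be a smooth even function on the sphere, supported in the caps of radius $1/2$ about $\pm e_n$. Assume that $\max\psi=t$ and $\|\psi\|_{C^2}\le c_n$, with $c_n$ small. Then $r_K=1+\psi$ is the radial function of a symmetric convex body $K$. If $d$ is the geodesic distance between $\theta$ and $\phi$, Taylor's formula gives
\[
r_K(\phi)\cos d\le r_K(\theta)+|\nabla_S\psi(\theta)|\,d-d^2/10 .
\]
Hence $h_K\le r_K+\frac52|\nabla_S\psi|^2$. Since $\int r_K^n\,d\sigma\int r_K^{-n}d\sigma\ge1$, it follows that
\[
|K||K^\circ|\ge(1-\eps)\,\omega_n^2\qquad\text{for every }\eps\ge C_n\int|\nabla_S\psi|^2d\sigma .
\]

On the other hand, $d_{BM}(K)\ge c_nt$. Indeed, by symmetry it suffices to consider inclusions $E\subset K\subset(1+s)E$ with $E$ centred and $s\le1$. The quadratic form defining $E$ is then $1+O(s)$ on the sphere outside the two caps. By equivalence of norms on the space of quadratic forms, it is $1+O_n(s)$ on the whole sphere. So $t\le C_ns$.

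We make three choices of $\psi$, with $t\to0$.
\begin{enumerate}
\item Let $\psi=t\psi_0$ with $\psi_0$ fixed. We can take $\eps=C_nt^2$.
\item Let $\psi$ consist of two rescaled bumps of height $t$ and radius $L\sqrt t$, with $L$ large in terms of $n$. We can take $\eps=C_nt^{(n+1)/2}$.
\item For $n=3$, let $\psi=t\,\zeta(\log d/\log t)$, where $d$ is the distance to $\{\pm e_3\}$. Here $\zeta:\R\to[0,1]$ is smooth, vanishes on $(-\infty,\frac18]$ and equals $1$ on $[\frac14,\infty)$. Then $\|\psi\|_{C^2}\le C\sqrt t$. The gradient is supported in $t^{1/4}\le d\le t^{1/8}$, where it is at most $Ct/(d\log(1/t))$. We can take $\eps=Ct^2/\log(1/t)$.
\end{enumerate}
These show that Theorem~\ref{bodies}(b) is optimal for $n=2$, $n\ge4$ and $n=3$, respectively.

In the first example, $|K\triangle E|\ge c_nt$ for every centred ellipsoid $E$ and all small $t$. Otherwise, along a sequence $t\to0$, there would be ellipsoids with $|K\triangle E|=o(t)$. They converge to $B_2^n$, and their quadratic forms are $1+o(t)$ in $L^1$ outside the caps, hence uniformly on the sphere. This gives $|K\triangle B_2^n|=o(t)$, which is false. So Theorem~\ref{bodies}(a) is optimal.

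For the same $K$, take any non-increasing profile $\rho$ such that $s\mapsto\rho(e^s)$ is log-concave. Put $f(x)=\rho(\|x\|_K^2)$ and $g(y)=\rho(\|y\|_{K^\circ}^2)$. Then \eqref{dual} holds at the centre $z=0$, and
\[
\int f\int g=\omega_n^{-2}|K||K^\circ|\,Z_\rho^2\ge(1-C_nt^2)Z_\rho^2 .
\]
Passing to angular marginals gives $\cA\ge\inf_E|K\triangle E|/|K|\ge c_nt$. So the exponent $2$ in Theorem~\ref{main} is optimal in every dimension and for every such profile.

\end{document}
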